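\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\Div}{\operatorname{div}}
\def\mand{\qquad\mbox{and}\qquad}

\begin{document}

\title[Classical Schottky groups and sphere packings]{Limit sets of classical Schottky groups and the density of sphere packings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the supremum of the Hausdorff dimensions of limit sets of classical Schottky groups acting on the $d$-dimensional sphere is $d/2+d^{O(1)}\Delta_d^{1/2}$, where $\Delta_d$ is the sphere packing density of $\R^d$. Thus the excess over $d/2$ is positive and exponentially small, and in high dimensions this extremal problem, studied by R.~Phillips and P.~Sarnak (1985) and P.~Doyle (1988), is equivalent to the sphere packing problem up to polynomial factors. Furthermore, we show that the least rank of a classical Schottky group whose limit set has dimension greater than $d/2$ is $\exp(d^{O(1)}\Delta_d^{-1/2})$, which is doubly exponential in $d$.
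\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Motivation and background}
We are concerned with how large a group playing ping pong on round balls can be.

Namely, let $s\ge 2$ and let $B_1,\ldots,B_{2s}$ be pairwise disjoint closed round balls in the sphere $\R^d\cup\{\infty\}$. Suppose that for $i=1,\ldots,s$ an orientation preserving M\"obius map $\gamma_i$ sends the exterior of $B_i$ onto the interior of $B_{s+i}$. Then $\gamma_1,\ldots,\gamma_s$ freely generate a discrete group $\Gamma$, called a \emph{classical Schottky group} of rank $s$. We write $\delta(\Gamma)$ for the Hausdorff dimension of its limit set, which is also the exponent of convergence of its Poincar\'e series, and define
\[
D_d=\sup_\Gamma\delta(\Gamma),
\]
where $\Gamma$ runs over classical Schottky groups of all ranks.

One has $D_1=1$. Phillips and Sarnak~\cite[Theorem~5.4]{PS} have shown that $D_d<d$ for $d\ge3$. Doyle~\cite{Doy} has proved their conjecture that $D_2<2$, answering a question which goes back to Schottky and Burnside, and has asked for the best constant. For odd $d\ge3$, Bowen~\cite{Bow} has extended the existence of such a gap to all convex cocompact free groups. These results separate $D_d$ from $d$ but do not locate it.

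The value $d/2$ plays a special role here, since $\delta(\Gamma)>d/2$ exactly when the spectrum of the associated hyperbolic manifold starts below that of hyperbolic space. For $d=2$ groups of this kind have been constructed by Akaza~\cite{Aka}. On the other hand, by~\cite{PS} their rank has to grow at least linearly in $d$. This leads to a second extremal quantity: we define $s_d$ as the least rank of a classical Schottky group with $\delta(\Gamma)>d/2$.

Here we determine both $D_d-d/2$ and $\log s_d$ up to a power of $d$. The answer involves the \emph{sphere packing density} $\Delta_d$, that is, the supremum of the densities of packings of $\R^d$ by congruent balls.

\begin{thm}\label{thm:dim}
For $d\ge1$ we have
\[
\left(\frac{d}{\log 2d}\right)^{1/2}\Delta_d^{1/2}\ll D_d-\frac d2\ll d^5\Delta_d^{1/2}.
\]
\end{thm}

\begin{thm}\label{thm:rank}
For $d\ge1$ we have
\[
d^{-5}\Delta_d^{-1/2}\ll\log s_d\ll (d\log 2d)^{1/2}\Delta_d^{-1/2}.
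\]
\end{thm}

In the spectral language of~\cite{Doy,PS}, Theorem~\ref{thm:dim} says that the best universal lower bound for the bottom of the spectrum of a classical Schottky manifold of dimension $d+1$ is
\[
d^2/4-d^{O(1)}\Delta_d ,
\]
see~\eqref{eq:Sul} below.

Besides the elementary inequality $\Delta_d\ge2^{-d}$, we have the bounds
\begin{equation}\label{eq:Delta}
d^22^{-d}\ll\Delta_d\le2^{-(0.599+o(1))d}
\end{equation}
of Klartag~\cite{Kla} and of Kabatiansky and Levenshtein~\cite{KL}. They give the following explicit estimates.

\begin{cor}\label{cor:explicit}
For all sufficiently large $d$ we have
\[
2^{-d/2}\le D_d-\frac d2\le2^{-0.299d}
\]
and
\[
\exp\left(2^{0.299d}\right)\le s_d\le\exp\left(2^{d/2}\right).
\]
\end{cor}

As in~\cite{Doy,PS}, we pass to a Neumann problem outside a family of disjoint hemispheres. The hemispheres contribute a boundary term, which in Section~\ref{sec:boundary} we move into thin shells around them. The shells are handled in Section~\ref{sec:count}, where we sort the balls by radius, spread the contribution of each of them over a much larger region, and count how many of these regions overlap. It is this count which produces $\Delta_d$. The matching examples come from superimposing dense packings at many scales.

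\subsection{Notation and conventions}
Each of $U=O(V)$, $U\ll V$ and $V\gg U$ means that $|U|\le cV$ with an absolute constant $c$. In particular, implied constants never depend on $d$ or on the balls. The symbol $o(1)$ refers to $d\to\infty$, uniformly in everything else.

We write $B(c,r)$ for a closed ball in $\R^d$, $\omega_d$ for the volume of $B(0,1)$, $|P|$ for the volume of $P\subseteq\R^d$, and $\mathbf 1[\cdot]$ for the indicator of a condition. Let
\[
\bH=\{z=(x,y):~x\in\R^d,\ y>0\}
\]
be the upper half-space model of hyperbolic space, with $\R^d$ identified with $\R^d\times\{0\}$. All lengths and gradients in our formulas are Euclidean.

A \emph{configuration} is a finite family $\cF$ of pairwise disjoint balls $B_j=B(c_j,r_j)$. After a conjugation, the balls which define a classical Schottky group form a configuration. For $z\in\R^{d+1}$ we set
\[
\rho_j=|z-c_j|,\qquad u_j=\rho_j-r_j,\qquad e_j=(z-c_j)/\rho_j,
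\]
and we let
\[
\Omega=\{z\in\bH:~u_j\ge0\text{ for all }j\},\qquad S_j=\{z\in\bH:~u_j=0\}.
\]
Note that a point of $\Omega$ remains in $\Omega$ when it moves vertically upwards.

A \emph{test function} is the restriction to $\Omega$ of a real Lipschitz function with compact support in $\bH$. It need not vanish on the hemispheres $S_j$. By approximation, when proving inequalities for all test functions we may assume that they are smooth.

\section{Preliminaries on Schottky groups}

\subsection{The bottom of the spectrum}
For a classical Schottky group $\Gamma$, let $\lambda_0(\Gamma)$ be the bottom of the spectrum of the Laplacian on $\Gamma\backslash\bH$, that is, the infimum of the Rayleigh quotients of compactly supported Lipschitz functions. By the theorem of Elstrodt, Patterson and Sullivan, see~\cite[Theorems~2.17 and~2.21]{Sul},
\begin{equation}\label{eq:Sul}
\lambda_0(\Gamma)=\frac{d^2}4-\max\left\{0,\,\delta(\Gamma)-\frac d2\right\}^2 .
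\end{equation}

We use the measure $dm=y\,dx\,dy$, and for a test function $g$ we define
\[
\cE(g)=\int_\Omega|\nabla g|^2\,dm,\qquad \cM(g)=\int_\Omega\frac{g^2}{y^2}\,dm
\]
and
\begin{equation}\label{eq:B}
\begin{split}
\cB(g)&=\sum_j\frac d{2r_j}\int_{S_j}g^2y\,dS\\
&=\frac d2\sum_j\int_{B_j}g\left(x,\sqrt{r_j^2-|x-c_j|^2}\right)^2dx,
\end{split}
\end{equation}
where $dS$ is the Euclidean area element. Finally, let
\[
\eta(\cF)=\sup_{g\ne0}\frac{\cB(g)-\cE(g)}{\cM(g)}.
\]
The next statement is a form of the reduction to the Neumann problem used in~\cite{PS}.

\begin{lem}\label{lem:spec}
The following hold.
\begin{enumerate}
\item[(i)] If $\Gamma$ is a classical Schottky group with configuration $\cF$ and $\delta(\Gamma)>d/2$, then $(\delta(\Gamma)-d/2)^2\le\eta(\cF)$.
\item[(ii)] If $\cF$ has $N\ge3$ balls and $\eta(\cF)>0$, then there is a classical Schottky group $\Gamma$ of rank $N-1$ with $\delta(\Gamma)\ge d/2+\eta(\cF)^{1/2}$.
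\end{enumerate}
\end{lem}

\begin{proof}
For $f=y^{d/2}g$ we have
\[
y^{1-d}|\nabla f|^2=y|\nabla g|^2+\frac d2\,\frac{\partial (g^2)}{\partial y}+\frac{d^2g^2}{4y}
\mand y^{-d-1}f^2=\frac{g^2}y.
\]
Integrating over $\Omega$, we see that the hyperbolic Rayleigh quotient of $f$ on $\Omega$ equals
\[
\frac{d^2}4-\frac{\cB(g)-\cE(g)}{\cM(g)}.
\]

In~(i) the set $\Omega$ is a fundamental domain for $\Gamma$, so $\lambda_0(\Gamma)\ge d^2/4-\eta(\cF)$, and we apply~\eqref{eq:Sul}.

For~(ii), let $\iota_j$ be the inversion in the boundary of $B_j$. The maps $\iota_N\iota_j$, $j<N$, generate a classical Schottky group $\Gamma$ with the balls $B_j$ and $\iota_N(B_j)$, $j<N$. The manifold $\Gamma\backslash\bH$ is the double of $\Omega$ along the hemispheres. Every test function extends to it by reflection, with the same Rayleigh quotient. Hence $\lambda_0(\Gamma)\le d^2/4-\eta(\cF)$, and we apply~\eqref{eq:Sul} again.
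\end{proof}

\subsection{Balls close to a point}
Suppose that $n$ points $w_i$ of a Euclidean space have mutual distances at least $2$ and lie within distance $a<\sqrt2$ of a point $z$. Then
\[
2n(n-1)\le\sum_{i<j}|w_i-w_j|^2\le n\sum_i|w_i-z|^2\le n^2a^2,
\]
which gives the inequality of Blichfeldt~\cite{Bli}
\begin{equation}\label{eq:Bli}
n\le\frac2{2-a^2}.
\end{equation}

\begin{lem}\label{lem:three}
For any $z\in\R^{d+1}$ and $r>0$ there are at most two indices $j$ with $r_j\ge r$ and $u_j(z)\le r/8$.
\end{lem}

\begin{proof}
The $(d+1)$-dimensional balls with centres $c_j$ and radii $r_j$ are disjoint. For each $j$ in question, the corresponding ball contains a ball of radius $r$ whose centre is within $9r/8$ of $z$. It remains to use~\eqref{eq:Bli} with $a=9/8$.
\end{proof}

\section{Counting balls in a configuration}\label{sec:count}

In this section and the next, $d$ is sufficiently large. We fix a configuration and a test function $g$, and write $\cE$, $\cM$, $\cB$ for $\cE(g)$, $\cM(g)$, $\cB(g)$.

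\subsection{Some counting results for balls of the same size}
Let $q=1+1/d$. The \emph{size} $t_j$ of $B_j$ is the least integer power of $q$ with $t_j\ge r_j$. Note that an interval $[t,Kt]$ with $K\ge2$ contains $O(d\log K)$ possible sizes. We denote by $\nu(a)$ the largest number, over all $t$, of centres $c_j$ with $t_j=t$ which lie in one ball of radius $at$.

The second of the following bounds is a weak form of an estimate of Rankin~\cite{Ran}.

\begin{lem}\label{lem:count}
We have
\begin{enumerate}
\item[(i)] $\nu(a)\le9$ for $a\le9/8$;
\item[(ii)] $\nu(a)\ll d\,(8a/9)^d$ for $a\ge9/8$;
\item[(iii)] $\nu(a)\ll\Delta_d\,a^d$ for $a\ge d^3$.
\end{enumerate}
\end{lem}

\begin{proof}
After rescaling, we have to bound the number $n$ of points with mutual distances at least $2$ in $B(0,b)$, where $b=qa$. Note that $b^d\le ea^d$.

If $b\le4/3$ then $n\le9$ by~\eqref{eq:Bli}. This gives~(i), and also~(ii) in this range.

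Let $b\ge4/3$. For $|c|\le b$, the volume of $B(c,4/3)\cap B(0,b)$ is smallest when $|c|=b$. In that case this convex set contains a segment of length $4/3$ on its axis and a perpendicular $(d-1)$-dimensional disk of radius
\[
\frac43\sqrt{1-\frac4{9b^2}}\ge\frac2{\sqrt3}>\frac98 .
\]
Hence its volume is at least $\omega_{d-1}(9/8)^d/d$. By~\eqref{eq:Bli}, no point lies in more than $9$ of the balls of radius $4/3$ around our $n$ points. Therefore
\[
n\,\omega_{d-1}(9/8)^d/d\le9\,\omega_db^d,
\]
and~(ii) follows since $\omega_d\le2\omega_{d-1}$.

For~(iii), the points which lie in a cube of side $2d$ can be repeated with period $2d+2$ to give a packing of unit balls. So there are at most $e\Delta_d(2d)^d/\omega_d$ of them. The cubes of a grid of side $2d$ which meet $B(0,b)$ lie in $B(0,b+2d^{3/2})$, and thus have total volume $O(\omega_db^d)$. The result follows.
\end{proof}

\subsection{Paths above the hemispheres}
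For $R\ge2$ we define
\[
P_j(R)=B(c_j,Rt_j)\setminus\bigcup_{i:~r_i\ge8Rt_j}B_i .
\]
Clearly $(x,8Rt_j)\in\Omega$ for all $x\in P_j(R)$.

\begin{lem}\label{lem:P}
For $R\ge2$ the following hold.
\begin{enumerate}
\item[(i)] We have $|P_j(R)|\ge|B(c_j,Rt_j)|/(4R^2)$.
\item[(ii)] If $x,x'\in B(c_j,Rt_j)$ and both $(x,8Rt_j)$ and $(x',8Rt_j)$ lie in $\Omega$, then $[x,x']\times\{y\}\subseteq\Omega$ for all $y\ge9Rt_j$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma~\ref{lem:three}, at most two of the removed balls $B_i$ meet $B(c_j,Rt_j)$. Take a two-dimensional plane through $c_j$ and their centres. The orthogonal projections of these $B_i$ to this plane miss the disk of radius $r_j\ge t_j/2$ around $c_j$. The projection of the uniform measure on $B(c_j,Rt_j)$ has a radially decreasing density, so this disk receives at least the proportion $1/(4R^2)$ of it. This proves~(i).

For~(ii), let $\phi(w)=|w-c_i|^2-r_i^2$ for an arbitrary $i$, and let
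\[
x_\alpha=(1-\alpha)x+\alpha x',\qquad 0\le\alpha\le1.
\]
Then
\[
\phi(x_\alpha)=(1-\alpha)\phi(x)+\alpha\phi(x')-\alpha(1-\alpha)|x-x'|^2\ge-65R^2t_j^2>-y^2,
\]
as required.
\end{proof}

We join $z=(x,y)$ to $z'=(x',y')$, where $y'\ge y$, by moving first vertically and then horizontally. If this path lies in $\Omega$, then by the Cauchy inequality
\begin{equation}\label{eq:path}
\begin{split}
|g(z)-g(z')|^2\le{}&2\log\frac{y'}y\int_y^{y'}|\nabla g(x,v)|^2v\,dv\\
&+2|x-x'|^2\int_0^1|\nabla g(x_\alpha,y')|^2\,d\alpha .
\end{split}
\end{equation}
We call these the vertical and horizontal terms.

Let $Z_j(R)$ be a random point which is uniformly distributed on
\[
P_j(R)\times[9R^2t_j,18R^2t_j]\subseteq\Omega .
\]
Its height $y'$ has density at most $y'/(81R^4t_j^2)$. Hence, when we average~\eqref{eq:path} over $z'=Z_j(R)$ with $x\in B(c_j,Rt_j)$, the product of $|x-x'|^2$ and this density is
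\begin{equation}\label{eq:horiz}
O(R^{-2}y').
\end{equation}
Writing $\Ex$ for the expectation, we define
\[
\cS(R)=\sum_j\omega_dt_j^d\;\Ex\,g(Z_j(R))^2 .
\]

\subsection{Sums over shells}
We first bound the integrals of $g^2$ near the hemispheres in terms of $\cS(d^3)$.

\begin{lem}\label{lem:shell}
For $1\le\mu\le9/8$ we have
\[
\sum_j\frac1{r_j^2}\int_{\Omega}\mathbf 1[\rho_j\le\mu r_j]\,g^2\,dm\ll d^2\cE+\mu^d\cS(d^3).
\]
\end{lem}

\begin{proof}
Let $R=d^3$. Fix $j$ and write $t=t_j$, so that $r_j^{-2}\le4t^{-2}$. A point $z=(x,y)\in\Omega$ with $\rho_j\le\mu r_j$ has $x\in B(c_j,\mu t)$ and $y\le2t$. By Lemma~\ref{lem:P}(ii), the path from $z$ to $z'=Z_j(R)$ lies in $\Omega$. We use
\[
g(z)^2\le2g(z')^2+2|g(z)-g(z')|^2
\]
together with~\eqref{eq:path}, take the expectation, integrate against $t^{-2}dm(z)$ and sum over $j$. The terms $g(z')^2$ contribute $O(\mu^d\cS(R))$. The remaining terms give the integral of $|\nabla g|^2\,dm$ over $\Omega$ with a certain weight, and it is enough to show that this weight is $O(d^2)$.

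The vertical term of index $j$ contributes at $(x,v)$ only if $x\in B(c_j,\mu t)$ and $v\le18R^2t$. Its contribution is then at most a constant multiple of
\[
t^{-2}\int_0^{\min\{v,2t\}}y\log\frac{18R^2t}y\,dy\ll\min\{1,v/t\}\log R.
\]
By Lemma~\ref{lem:count}(i), at most $9$ indices of each size contribute. Summing over the sizes $t\ge v/(18R^2)$ we obtain $O(d(\log R)^2)=O(d^2)$.

For the horizontal term we fix $0<\alpha<1$. Let $p_j$ be the density of $x_\alpha$ when $x$ and $x'$ are independent and uniform in $B(c_j,\mu t)$ and $B(c_j,Rt)$, respectively. By Lemma~\ref{lem:P}(i), replacing $P_j(R)$ with $B(c_j,Rt)$ costs a factor of at most $4R^2$, which is cancelled by~\eqref{eq:horiz}. So the contribution of $j$ at $(w,y')$ is
\[
O\left(\omega_d(\mu t)^dp_j(w)\right),
\]
and it vanishes unless $9R^2t\le y'\le18R^2t$. This last condition leaves $O(d)$ sizes.

Now $p_j$ is the translate by $c_j$ of the convolution of the uniform densities on $B(0,(1-\alpha)\mu t)$ and $B(0,\alpha Rt)$. Hence for either of the values $a=(1-\alpha)\mu$ and $a=\alpha R$ we have
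\[
\sum_{j:~t_j=t}\omega_d(\mu t)^dp_j(w)\le\nu(a)(\mu/a)^d .
\]
If $\alpha R\ge9/8$, we take $a=\alpha R$ and get $O(d)$ from Lemma~\ref{lem:count}(ii). Otherwise we take $a=(1-\alpha)\mu$ and get at most $9(1-\alpha)^{-d}\ll1$ from Lemma~\ref{lem:count}(i). Thus the horizontal weight is also $O(d^2)$.
\end{proof}

We now give two bounds on $\cS(d^3)$, one for each of our theorems.

\begin{lem}\label{lem:S1}
We have $\cS(d^3)\ll d^7\Delta_d\,\cM$.
\end{lem}

\begin{proof}
Let $R=d^3$. By Lemma~\ref{lem:P}(i), the density of $Z_j(R)$ with respect to $y^{-2}dm$ is at most $8R^{2-d}/(\omega_dt_j^d)$. A given point lies in the range of $Z_j(R)$ for $O(d\,\nu(R))$ indices $j$. So $\cS(R)\ll dR^{2-d}\nu(R)\cM$, and we apply Lemma~\ref{lem:count}(iii).
\end{proof}

\begin{lem}\label{lem:S2}
If the configuration has at most $K$ balls, where $K\ge2^d$, then $\cS(d^3)\ll d^7\Delta_d(\log K)^2\cE$.
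\end{lem}

\begin{proof}
Let $R\ge2$ and $R'\ge2R$, and take $Z=Z_j(R)$ and $Z'=Z_j(R')$ to be independent. By Lemma~\ref{lem:P}(ii), used with $R'$, the path from $Z$ to $Z'$ lies in $\Omega$. The horizontal coordinates $x$ and $x'$ of both points have densities at most $4R^{2-d}/(\omega_dt_j^d)$. Since $\max\{\alpha,1-\alpha\}\ge1/2$, the density of $x_\alpha$ is at most $2^d$ times this bound. Therefore~\eqref{eq:path} and~\eqref{eq:horiz} give
\begin{equation}\label{eq:step}
\begin{split}
\omega_dt_j^d\;&\Ex|g(Z)-g(Z')|^2\\
&\ll R^{2-d}\left(\log\frac{R'}R\int_{C_j}|\nabla g|^2\,dm+\frac{2^d}{(R')^2}\,\cE\right),
\end{split}
\end{equation}
where
\[
C_j=\Omega\cap\left(B(c_j,Rt_j)\times[9R^2t_j,18(R')^2t_j]\right).
\]

For $(R,R')=(2^nK,2^{n+1}K)$, $n=0,1,\ldots$, the right hand side of~\eqref{eq:step} is $O((2^nK)^{2-d}\cE)$. As $g$ has compact support, $g(Z_j(2^nK))=0$ for large $n$. So the Minkowski inequality yields
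\[
\omega_dt_j^d\;\Ex\,g(Z_j(K))^2\ll K^{2-d}\cE,
\]
and hence $\cS(K)\ll K^{3-d}\cE\le2^{-d}\cE$.

Next we take $(R,R')=(d^3,K)$. Each point lies in $O(d\,\nu(R)\log K)$ of the sets $C_j$. Summing~\eqref{eq:step} over $j$ and using Lemma~\ref{lem:count}(iii), we derive
\[
\cS(d^3)\ll\cS(K)+d^7\Delta_d(\log K)^2\cE+d^{6-3d}\cE .
\]
Since $\Delta_d\ge2^{-d}$, the result follows.
\end{proof}

\section{Bounding the boundary term}\label{sec:boundary}

\subsection{A vector field}
Bounding a Neumann eigenvalue by means of a vector field is a standard device, see~\cite{Doy,Hol}. For a vector field $X$ we write $\Div X=y^{-1}\nabla\cdot(yX)$ for its divergence with respect to $m$. Thus
\[
\Div e_j=(d+1)/\rho_j .
\]
We also set
\[
T=5\log d .
\]

\begin{lem}\label{lem:field}
There is a Lipschitz vector field $X$ on $\Omega$ such that
\begin{enumerate}
\item[(i)] $X\cdot e_j\ge d/(2r_j)$ on $S_j$ for every $j$;
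\item[(ii)] $\Div X-|X|^2/0.99\ge-V$ almost everywhere, where
\[
V\ll\sum_j\frac1{r_j^2}\left(d^2Te^{-T}\,\mathbf 1\left[u_j\le\frac{Tr_j}d\right]+2^{-d/5}\,\mathbf 1\left[u_j\le\frac{2r_j}{\sqrt d}\right]\right).
\]
\end{enumerate}
\end{lem}

\begin{proof}
We take
\[
X=\sum_jX_j+\sum_pY_p,
\]
where $X_j$ is a radial field near $S_j$, the index $p$ runs over unordered pairs of balls, and $Y_p$ points out of the gap between two nearly tangent hemispheres.

\smallskip\noindent\emph{Step 1: the fields $X_j$.}
Let $\kappa(\tau)=0.55e^{-\tau}$ and $\vartheta=(1+T)\kappa(T)$. For $\tau\ge0$ define
\[
k(\tau)=\max\{0,\,(1+\tau)\kappa(\tau)-\vartheta\}.
\]
Then $k$ vanishes for $\tau\ge T$. Since $(1+\tau)^2e^{-\tau}\le4/e$, for $\tau<T$ we have
\begin{equation}\label{eq:k}
k+k'=\kappa-\vartheta,\qquad k\le\min\{0.55,(1+T)\kappa\},\qquad k^2\le0.81\kappa .
\end{equation}
Put
\[
u_j^*=\min\{u_i:~i\ne j,\ r_i\ge r_j/T^2\},
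\]
with $u_j^*=\infty$ if there is no such $i$. Let $\chi_j=1-u_j/u_j^*$ where $u_j<u_j^*$, and $\chi_j=0$ elsewhere. As the closed balls are disjoint, $\chi_j$ is Lipschitz on $\Omega$ and equals $1$ on $S_j$. Furthermore $|\nabla\chi_j|\le2/u_j^*$. With $\tau_j=du_j/r_j$ we define
\[
X_j=\chi_j\,\frac d{r_j}\,k(\tau_j)\,e_j .
\]
We say that $j$ is \emph{active} at a point if $\tau_j<T$ and $u_j<u_j^*$ there. We set $A_j=\chi_j(d/r_j)^2\kappa(\tau_j)$ if $j$ is active and $A_j=0$ otherwise.

The radii of two active balls differ by a factor greater than $T^2$, since otherwise we would have both $u_i<u_j$ and $u_j<u_i$. Hence for an active $j$,
\begin{equation}\label{eq:larger}
\sum_{i:~r_i>r_j}|X_i|\ll\frac d{T^2r_j}.
\end{equation}
Expanding the square and using~\eqref{eq:k} and~\eqref{eq:larger}, we obtain
\begin{equation}\label{eq:X2}
\Bigl|\sum_jX_j\Bigr|^2\le(0.81+o(1))\sum_jA_j .
\end{equation}

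Let $j$ be active. Then $(d+1)/\rho_j\ge(1-T/d)\,d/r_j$, so~\eqref{eq:k} gives
\begin{equation}\label{eq:divX}
\Div X_j\ge(1-o(1))A_j-\vartheta\frac{d^2}{r_j^2}-\frac{2d\,k(\tau_j)}{r_ju_j^*}.
\end{equation}
If $u_j^*\ge T^2r_j/d$, then $\chi_j\ge1/2$ and the last term is $O(A_j/T)$. Otherwise $u_j<u_j^*=u_i<T^2r_j/d$ for some $i$ with $r_i\ge r_j/T^2$. For a pair $p=\{i,j\}$ we write
\[
r_p=\min\{r_i,r_j\}\mand\sigma_p=u_i+u_j .
\]
In the present case we then have
\begin{equation}\label{eq:loss}
\sigma_p\le\frac{2T^4r_p}d\le\frac{r_p}{\sqrt d}
\mand
\frac{2d\,k(\tau_j)}{r_ju_j^*}\le\frac{3d}{r_p\sigma_p}.
\end{equation}
Since $u_j<u_i$, at a given point each pair $p$ arises in this way from at most one $j$.

\smallskip\noindent\emph{Step 2: the fields $Y_p$.}
For $p=\{i,j\}$ let $b_p=r_p/\sqrt d$ and define
\[
F_p(\sigma)=\frac{100}\sigma\max\left\{0,\ \min\{1,(b_p/\sigma)^{d/4}\}-2^{-d/4}\right\}
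\]
and
\[
Y_p=F_p(\sigma_p)(e_i+e_j).
\]
This field is Lipschitz, because $\sigma_p\ge|c_i-c_j|-r_i-r_j>0$. It vanishes unless $\sigma_p<2b_p$, in which case we call $p$ \emph{active}. We put
\[
h_p=1/\rho_i+1/\rho_j\mand A_p=d\,h_pF_p(\sigma_p)/3 .
\]

Let $p$ be active, so that $1/(2r_p)\le h_p\le2/r_p$. We have $\nabla\sigma_p=e_i+e_j$ and, by the law of cosines,
\begin{equation}\label{eq:cos}
|e_i+e_j|^2=\frac{(\rho_i+\rho_j)^2-|c_i-c_j|^2}{\rho_i\rho_j}\le2\sigma_ph_p .
\end{equation}
Differentiation shows that
\[
\sigma|F_p'(\sigma)|\le(1+d/4)F_p(\sigma)+25d\,2^{-d/4}/b_p .
\]
Therefore
\begin{equation}\label{eq:divY}
\begin{split}
\Div Y_p&\ge h_p\left((d+1)F_p(\sigma_p)-2\sigma_p|F_p'(\sigma_p)|\right)\\
&\ge A_p-O\left(2^{-d/5}r_p^{-2}\right).
\end{split}
\end{equation}
If $\sigma_p\le b_p$ then $F_p(\sigma_p)\ge50/\sigma_p$, and so
\begin{equation}\label{eq:gain}
\frac{3d}{r_p\sigma_p}\le\frac{A_p}2 .
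\end{equation}

Let $\xi_p=\sqrt{r_p\sigma_p}$. For an active $p$ we have $\sigma_p\le\xi_p\le2d^{-1/4}r_p$, and~\eqref{eq:cos} implies
\begin{equation}\label{eq:Ysize}
|Y_p|\ll1/\xi_p\mand|Y_p|/\xi_p\ll A_p/d .
\end{equation}
Suppose that $p\ne p'$ are active at the same point and $\xi_p\le\xi_{p'}$. Together they contain at least three indices $l$, each with $r_l\ge d^{1/4}\xi_p/2$ and $u_l\le\xi_{p'}$. By Lemma~\ref{lem:three},
\begin{equation}\label{eq:lac}
\xi_{p'}>d^{1/4}\xi_p/16\ge2\xi_p .
\end{equation}
Hence, with all sums taken over active pairs, \eqref{eq:Ysize} gives
\begin{equation}\label{eq:Y2}
\Bigl|\sum_pY_p\Bigr|^2\le2\sum_p|Y_p|\sum_{p':~\xi_{p'}\ge\xi_p}|Y_{p'}|\ll\frac1d\sum_pA_p .
\end{equation}

\smallskip\noindent\emph{Step 3: verification of \textup{(ii)}.}
The derivatives of $X_j$ and $Y_p$ vanish almost everywhere on the sets where $j$ and $p$, respectively, are not active. Combining \eqref{eq:divX}, \eqref{eq:loss}, \eqref{eq:divY} and~\eqref{eq:gain}, we get
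\[
\Div X\ge(1-o(1))\sum_jA_j+\frac12\sum_pA_p-V,
\]
where
\[
V\ll\vartheta d^2\sum_{j\text{ active}}r_j^{-2}+2^{-d/5}\sum_{p\text{ active}}r_p^{-2}.
\]
By Lemma~\ref{lem:three}, for each $j$ there is at most one active pair $p\ni j$ with $r_p=r_j$, and if there is one then $u_j\le2r_j/\sqrt d$. So $V$ satisfies the stated bound. On the other hand, by~\eqref{eq:X2} and~\eqref{eq:Y2},
\begin{align*}
\frac{|X|^2}{0.99}&\le\frac{1.1}{0.99}\Bigl|\sum_jX_j\Bigr|^2+\frac{11}{0.99}\Bigl|\sum_pY_p\Bigr|^2\\
&\le(0.9+o(1))\sum_jA_j+o(1)\sum_pA_p ,
\end{align*}
and~(ii) follows.

\smallskip\noindent\emph{Step 4: verification of \textup{(i)}.}
At a point of $S_j$ the index $j$ is active and $X_j\cdot e_j=(0.55-\vartheta)d/r_j$. Any other active index $i$ has $u_i^*>0=u_j$, which forces $r_i>T^2r_j$. By~\eqref{eq:larger}, these indices contribute $o(d/r_j)$.

If $j\in p$ then $Y_p\cdot e_j\ge0$. If $p$ is active and $j\notin p$, then Lemma~\ref{lem:three} gives $\min\{r_p,r_j\}<8\sigma_p$. As $8\sigma_p<r_p$, this means that $r_j<8\sigma_p\le8\xi_p$. By~\eqref{eq:Ysize} and~\eqref{eq:lac}, all such pairs together contribute $O(1/r_j)$. Thus $X\cdot e_j\ge(0.55-o(1))d/r_j$, which proves~(i).
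\end{proof}

\subsection{The main inequality}

\begin{lem}\label{lem:main}
We have
\[
\cB\le0.995\,\cE+O\left(d^2(\log d)\,\cS(d^3)\right).
\]
\end{lem}

\begin{proof}
By Lemma~\ref{lem:field} and the divergence theorem,
\begin{align*}
\cB&\le\sum_j\int_{S_j}g^2\,(X\cdot e_j)\,y\,dS=-\int_\Omega\left(2g\,\nabla g\cdot X+g^2\Div X\right)dm\\
&\le0.99\,\cE+\int_\Omega\left(\frac{|X|^2}{0.99}-\Div X\right)g^2\,dm\le0.99\,\cE+\int_\Omega Vg^2\,dm .
\end{align*}
We apply Lemma~\ref{lem:shell} with $\mu=1+T/d$ and with $\mu=1+2/\sqrt d$ to the two parts of $V$. This gives
\[
\int_\Omega Vg^2\,dm\ll\left(d^4Te^{-T}+d^22^{-d/5}\right)\cE+\left(d^2T+2^{-d/5}e^{2\sqrt d}\right)\cS(d^3).
\]
Since $T=5\log d$, the coefficient of $\cE$ here is $o(1)$, and the result follows.
\end{proof}

\section{Proofs of the main results}

\subsection{Packings with many scales}
We now allow any $d\ge1$ and construct configurations with a large boundary term.

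\begin{lem}\label{lem:constr}
Let $M\ge1$ be an integer and let $L=M\log(20d)$. There exist a configuration of $N\ge3$ balls, with $\log N\ll dL$, and a test function $g$ such that
\[
\cB(g)\ge\frac d{20}\min\{1,M\Delta_d\},\qquad\cE(g)\le\frac7L,\qquad\cM(g)\le9L .
\]
\end{lem}

\begin{proof}
Let $\ell=6dLe^{2L}$ and $Q=[0,\ell]^d$. Fix a periodic packing $\mathcal P$ of disjoint closed unit balls of density at least $\Delta_d/2$. For $n=0,\ldots,M-1$ in turn, we add balls of radius $r=(20d)^{-n}$ with centres in $Q$ as follows.

Let $v$ be the total volume of the balls chosen so far. If $v>|Q|/2$ we add nothing. Otherwise, the points within distance $r$ of these balls occupy a volume of at most $(1+1/(20d))^dv\le0.53|Q|$. Averaging over translates of $r\mathcal P$, we find one in which the balls centred in the remaining part of $Q$ have total volume at least $0.47|Q|\Delta_d/2$. We add these balls.

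The resulting configuration lies in $[-1,\ell+1]^d$ and has total volume at least $\min\{1,M\Delta_d\}|Q|/5$. Since $\Delta_d\ge2^{-d}$ and $\ell>100$, it has $N\ge3$ balls. All radii exceed $e^{-L}$, while $(\ell+4)^d\le3|Q|$ and $\omega_d\ge d^{-d}$. Comparing volumes, we get $\log N\ll dL$.

Let $g_1:\R^d\to[0,1]$ be a $1$-Lipschitz function which equals $1$ on $[-1,\ell+1]^d$ and vanishes outside $[-2,\ell+2]^d$. Let $g_2$ be the continuous function which equals $1$ on $[-L,0]$, vanishes outside $[-2L,L]$ and is linear on the two remaining intervals. We define
\[
g(x,y)=|Q|^{-1/2}g_1(x)g_2(\log y).
\]
Over the proportion $(1-(20d)^{-2})^{d/2}\ge1/2$ of each ball $B_j$, the height of $S_j$ lies between $r_j/(20d)\ge e^{-L}$ and $1$. So the bound on $\cB(g)$ follows from~\eqref{eq:B}. Clearly $\cM(g)\le3\cdot3L$. Finally, $\nabla g_1$ is supported on a set of volume at most $(\ell+4)^d-\ell^d\le12d|Q|/\ell$, and hence
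\[
\cE(g)\le3\cdot\frac2L+\frac{12d}\ell\cdot\frac{e^{2L}}2=\frac7L .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:dim}}
Since $D_d\le d$ and $\Delta_d\ge2^{-d}$, for the upper bound we may assume that $d$ is large. By Lemmas~\ref{lem:S1} and~\ref{lem:main}, every configuration satisfies
\[
\eta(\cF)\le O\left(d^9(\log d)\,\Delta_d\right),
\]
and we apply Lemma~\ref{lem:spec}(i).

For the lower bound we use Lemma~\ref{lem:constr} with $M=\lceil100/\Delta_d\rceil$. Then $7/L\le1/40$, so $\cB(g)-\cE(g)\ge d/40$ and
\[
\eta(\cF)\ge\frac d{360L}\gg\frac{d\,\Delta_d}{\log2d}.
\]
It remains to apply Lemma~\ref{lem:spec}(ii).

\subsection{Proof of Theorem~\ref{thm:rank}}
For the upper bound we use Lemma~\ref{lem:constr} with
\[
M=100+\left\lceil100\,(d\,\Delta_d\log 20d)^{-1/2}\right\rceil .
\]
Both $dL$ and $dM\Delta_dL$ exceed $140$, so $\cB(g)>\cE(g)$. By Lemma~\ref{lem:spec}(ii) we have $s_d<N$. From~\eqref{eq:Delta} we see that $d\,\Delta_d\log2d\ll1$, and therefore
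\[
\log s_d\ll dM\log2d\ll(d\log2d)^{1/2}\Delta_d^{-1/2}.
\]

Since $s_d\ge2$, for the lower bound we may assume that $d$ is large. Let $\Gamma$ have rank $s_d$ and $\delta(\Gamma)>d/2$, and put $K=\max\{2s_d,2^d\}$. By Lemma~\ref{lem:spec}(i), the configuration of $\Gamma$ admits a test function $g\ne0$ with $\cB(g)>\cE(g)$. As $g$ has compact support, $\cE(g)>0$. Lemmas~\ref{lem:S2} and~\ref{lem:main} now give
\[
\cE(g)\ll d^9(\log d)\,\Delta_d(\log K)^2\,\cE(g),
\]
so $\log K\gg d^{-5}\Delta_d^{-1/2}$. By~\eqref{eq:Delta} this excludes $K=2^d$ for large $d$. Thus $K=2s_d$, which gives the desired bound.

\subsection{Proof of Corollary~\ref{cor:explicit}}
We substitute~\eqref{eq:Delta} in Theorems~\ref{thm:dim} and~\ref{thm:rank}. The lower bound on $\Delta_d$ shows that $2^{d/2}(D_d-d/2)\to\infty$ and $2^{-d/2}\log s_d\to0$. The other two inequalities follow from the upper bound on $\Delta_d$, since $0.599/2>0.299$.

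\section{Comments}

\subsection{The exponential rate}
By Theorems~\ref{thm:dim} and~\ref{thm:rank}, for $d\ge2$ the three quantities
\[
\log(1/\Delta_d),\qquad-2\log(D_d-d/2),\qquad2\log\log s_d
\]
differ by $O(\log d)$. So the gap between the exponents in Corollary~\ref{cor:explicit} is due only to what is not known about $\Delta_d$. Improvements of~\eqref{eq:Delta}, such as those in the recent preprints~\cite{GGS,Zub}, carry over at once. Conversely, an upper bound on $D_d-d/2$ gives an upper bound on the density of sphere packings.

\subsection{Tangent balls and infinite families}
The inequality
\[
\cB(g)\le\cE(g)+O\left(d^{10}\Delta_d\right)\cM(g),
\]
which we have proved for large $d$, remains valid for every family of balls in $\R^d$ with disjoint interiors. Indeed, the support of $g$ meets only finitely many of the corresponding half-balls. We may discard the others, multiply all radii by $1-\varepsilon$ and let $\varepsilon\to0$.

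\subsection{Small dimensions and polynomial factors}
Our upper bound on $D_d$ is of interest only for large $d$, and it says nothing about the numerical value of $D_2$. We have also made no attempt to optimise the factor $d^5$. The proofs suggest that an asymptotic formula for $D_d-d/2$ would involve a version of $\Delta_d$ for balls of varying radii, namely the largest volume fraction which can be packed per unit of $\log r$.

\begin{thebibliography}{99}

\bibitem{Aka} T. Akaza, `Poincar\'e theta series and singular sets of Schottky groups', \emph{Nagoya Math. J.}, \textbf{24} (1964), 43--65.

\bibitem{Bli} H. F. Blichfeldt, `The minimum value of quadratic forms, and the closest packing of spheres', \emph{Math. Ann.}, \textbf{101} (1929), 605--608.

\bibitem{Bow} L. Bowen, `Cheeger constants and $L^2$-Betti numbers', \emph{Duke Math. J.}, \textbf{164} (2015), 569--615.

\bibitem{Doy} P. G. Doyle, `On the bass note of a Schottky group', \emph{Acta Math.}, \textbf{160} (1988), 249--284.

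\bibitem{GGS} N. Gargava, M. Gr\"obner and M. Simkin, `A cyclotomic gluing construction for lattice sphere packings', \emph{Preprint}, 2026, arXiv:2610.12619.

\bibitem{Hol} C. J. Holland, `A minimum principle for the principal eigenvalue for second-order linear elliptic equations with natural boundary conditions', \emph{Comm. Pure Appl. Math.}, \textbf{31} (1978), 509--519.

\bibitem{KL} G. A. Kabatiansky and V. I. Levenshtein, `Bounds for packings on a sphere and in space', \emph{Problems Inform. Transmission}, \textbf{14} (1978), 1--17.

\bibitem{Kla} B. Klartag, `Lattice packing of spheres in high dimensions using a stochastically evolving ellipsoid', 2025, arXiv:2504.05042.

\bibitem{PS} R. S. Phillips and P. Sarnak, `The Laplacian for domains in hyperbolic space and limit sets of Kleinian groups', \emph{Acta Math.}, \textbf{155} (1985), 173--241.

\bibitem{Ran} R. A. Rankin, `The closest packing of spherical caps in $n$ dimensions', \emph{Proc. Glasgow Math. Assoc.}, \textbf{2} (1955), 139--144.

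\bibitem{Sul} D. Sullivan, `Related aspects of positivity in Riemannian geometry', \emph{J. Differential Geom.}, \textbf{25} (1987), 327--351.

\bibitem{Zub} N. Zubrilina, `Beyond Cohn--Elkies', \emph{Preprint}, 2026, arXiv:2612.31342.

\end{thebibliography}

\end{document}
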